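# Sharp pole-order bounds and the cohomology of complex varieties in single exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oaku and Takayama proved that the cohomology of the complement of a hypersurface of degree $\delta$ in $\mathbb C^n$, with coefficients in a rank one local system, is computable. We compute it in time $\delta^{O(n)}$. We also compute all Betti numbers of an arbitrary complex quasi-projective variety in single exponential time, and in polynomial space. The main tool is a sharp bound: on the complement of an arbitrarily singular projective hypersurface, an exact $k$-form with pole order $q$ has a primitive with pole order $q+k-1$. The case of top-degree forms proves a conjecture of Dimca.

## 1. Introduction

### Previous results

Oaku and Takayama [OT] compute the cohomology of $U=\mathbb C^n\setminus\{f=0\}$, with constant or rank one coefficients, using Gröbner bases in the Weyl algebra. Walther extended the method to complements of arbitrary affine varieties, to cup products and to projective varieties [W1–W3]. These papers give no complexity bounds.

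For varieties given by $s$ polynomials of degree at most $\delta$ in $n$ variables, the best general bound I know of is $(s\delta)^{2^{O(n)}}$, obtained by triangulation [BPR]. Single exponential bounds are known for the first $\ell$ Betti numbers when $\ell$ is fixed (Basu [Ba]). For *smooth projective* varieties, Scheiblechner computes all Betti numbers in time $\delta^{O(n^4)}$ [S2]. He also showed that the general problem is PSPACE-hard [S1].

Degree bounds for *generators* of de Rham cohomology are known. For the complement of a projective hypersurface, forms of pole order $k$ generate $H^k$ (Deligne–Dimca [DD]). For smooth affine varieties see [S3].

An algorithm also needs a bound on the *relations*, that is, on primitives of exact forms. Griffiths [Gr] treated smooth hypersurfaces. For singular ones, Dimca [Di] gave a bound that depends on a resolution of singularities. Dimca's conjecture, in the form given by Lairez [La], says that the $(n+1)$-st higher Griffiths–Dwork reduction always detects exactness of $n$-forms on $\mathbb P^n$.

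### New results

Cohomology is taken in the classical topology with complex coefficients, and $b_k=\dim H^k$. Fix a number field $\mathbb K\subset\mathbb C$. Input polynomials are lists of monomials with coefficients in $\mathbb K$, and all input numbers have bit size at most $\tau$. We take $n\ge1$ and a degree bound $\delta\ge3$. All algorithms are deterministic, and time counts bit operations. The time and space bounds may use different implementations of linear algebra.

**Theorem 1.** *Let $f=f_1\cdots f_s\in\mathbb K[x_1,\dots,x_n]$ have degree at most $\delta$, with given nonconstant factors over $\mathbb K$. Let $a_1,\dots,a_s\in\mathbb K$. Let $\mathcal V$ be the local system on $U=\mathbb C^n\setminus\{f=0\}$ spanned by the branches of $\prod f_j^{a_j}$.*

*Bases of all the groups $H^k(U,\mathcal V)$, consisting of rational forms, can be computed in time $\delta^{O(n)}\tau^{O(1)}$. So can the cup product on $H^*(U,\mathbb C)$. The dimensions can be computed in space $(n\log(\delta\tau))^{O(1)}$.*

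No genericity of $f$ or of the $a_j$ is assumed. For computing bases, the time bound is optimal up to the constant in the exponent, since $b_n(U)\ge(\delta-1)^n$ for $f=1+\sum x_i^\delta$.

**Theorem 2.** *Let $Z,W\subset\mathbb P^n$ be algebraic sets defined by a total of $s$ forms of degree at most $\delta$, and let $S=Z\setminus W$.*

*(a) All the numbers $b_k(\mathbb P^n\setminus Z)$ and $\dim H^k_c(S)$, in particular all $b_k(Z)$, can be computed in time $(s\delta)^{O(n)}\tau^{O(1)}$.*

*(b) All the numbers $b_k(S)$ can be computed in time $\delta^{O(n^2)}(s\tau)^{O(1)}$.*

*All these numbers can be computed in space $(n\log(s\delta\tau))^{O(1)}$. Hence, by [S1], deciding whether $b_k(S)\le b$, given $S,k,b$, is PSPACE-complete.*

These theorems concern complex varieties and do not compute torsion. Both rest on a pole-order bound in the following setting.

Let $X=\mathbb P^{n_1}\times\dots\times\mathbb P^{n_\nu}$, with all $n_i\ge1$ and $\dim X=n$. Let $f_1,\dots,f_s$ be nonzero multihomogeneous forms over $\mathbb C$, with divisors $D_j$. Assume that $D=\sum D_j$ is ample; it need not be reduced. Put $U=X\setminus D$.

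Let $A_1,\dots,A_s$ be complex $e\times e$ matrices such that
$$\theta=\sum_j A_j\,df_j/f_j$$
descends to $U$ and satisfies $\theta\wedge\theta=0$. Put $\nabla=d+\theta\wedge$, and let $\mathcal L$ be its local system of flat sections. Differential forms take values in $\mathbb C^e$. For $B=\sum \beta_jD_j$ with $\beta_j\in\mathbb Z$, write
$$\Gamma^p(B)=H^0(X,\Omega^p_X(B)).$$

Call an integer $q\ge1$ **admissible** if no matrix $\sum_j m_j(A_j-q)$ with $0\ne m\in\mathbb Z_{\ge0}^s$ has an eigenvalue in $\mathbb Z_{\ge0}$. If $q$ is admissible, so is $q+1$. Every $q>\max_j\|A_j\|$ is admissible. In particular, every $q\ge1$ is admissible when all $A_j=0$.

**Theorem 3.** *Let $q$ be admissible.*

*(a) Every class in $H^k(U,\mathcal L)$ is represented by a closed form in $\Gamma^k((q+k)D)$.*

*(b) If a closed form $\omega\in\Gamma^k(qD)$ has class zero in $H^k(U,\mathcal L)$, then*
$$\omega=\nabla\eta\quad\text{for some }\eta\in\Gamma^{k-1}((q+k-1)D).$$

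*(c) The bound in (b) is sharp. For all $2\le k\le n$ there is a hypersurface $D\subset\mathbb P^n$ for which, with $\nabla=d$ and every sufficiently large $q$, one cannot replace $q+k-1$ by $q+k-2$.*

Part (a) is a twisted variant of [DD], included because we need it. The new content is in (b) and (c). Dimca's conjecture is deduced in §3. Section 5 proves the relative version needed for Theorem 2(b).

## 2. A splitting lemma

We use analytic sheaves and GAGA. Let $K(B)$ be the complex with terms
$$K(B)^p=\Omega_X^p(B+pD)$$
and differential $\nabla$. Let $h^k(B)$ be the cohomology of its finite-dimensional complex of global sections.

By Bott's formula and the Künneth formula, $\Omega_X^p$ tensored with an ample line bundle has no higher cohomology. Hence
$$h^k(B)=\mathbb H^k(X,K(B))\qquad\text{if $B$ is ample.}\tag{1}$$

A *resolution* will mean a projective birational morphism $\pi:Y\to X$ such that $Y$ is smooth, $\pi$ is an isomorphism over $U$, and $E=(\pi^*D)_{\rm red}=\sum E_i$ has simple normal crossings. Resolutions exist by Hironaka's theorem. They occur only in the proofs and are never computed. Let $K_Y(B)$ be the complex with terms $\Omega_Y^p(\pi^*(B+pD))$ and differential $\nabla$.

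**Lemma 4.** *In the derived category of sheaves of vector spaces on $X$, the pull-back $K(B)\to R\pi_*K_Y(B)$ has a left inverse $\operatorname{tr}$, which is the identity over $U$.*

Using currents to split a pull-back is a classical idea; see Wells [We]. The point here is that it preserves pole orders.

*Proof.* Put $\mathcal M_p=\mathcal O_X(B+pD)$. Let $\mathcal A^{p,l}$ and $\mathcal C^{p,l}$ denote smooth forms and currents of bidegree $(p,l)$. Consider the bigraded sheaves
$$\mathcal M_p\otimes_{\mathcal O_X}\mathcal A_X^{p,l},\qquad
\pi^*\mathcal M_p\otimes_{\mathcal O_Y}\mathcal A_Y^{p,l},\qquad
\mathcal M_p\otimes_{\mathcal O_X}\mathcal C_X^{p,l}.$$

Locally on $X$, choose an equation $\varphi$ of $D$ and a meromorphic function $\sigma_0$ generating $\mathcal M_0$. Then $\sigma_p=\sigma_0\varphi^{-p}$ generates $\mathcal M_p$, and
$$\xi_p=\varphi\,(\theta+d\sigma_p/\sigma_p)$$
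is holomorphic. Define
$$\bar\partial(\sigma_p\otimes T)=\sigma_p\otimes\bar\partial T,\qquad
\nabla'(\sigma_p\otimes T)=\sigma_{p+1}\otimes(\varphi\,\partial T+\xi_p\wedge T).\tag{2}$$
On $Y$ use the same formulas with $\sigma_p,\varphi,\xi_p$ pulled back.

These operators are independent of the choices, have square zero, and anticommute. For smooth $T$ this can be checked on the dense set $U$, where they are the two components of $d+\theta\wedge$. For currents it follows by continuity, since smooth forms are dense in currents.

By the Dolbeault–Grothendieck lemma, the three total complexes are fine resolutions of $K(B)$, $K_Y(B)$ and $K(B)$, respectively. Pull-back of smooth forms and push-forward of currents give maps
$$\mathcal M_p\otimes\mathcal A_X^{p,l}\longrightarrow
\pi_*(\pi^*\mathcal M_p\otimes\mathcal A_Y^{p,l})\longrightarrow
\mathcal M_p\otimes\mathcal C_X^{p,l}.$$
Both commute with $\partial$, with $\bar\partial$, and with multiplication by holomorphic forms from $X$. Hence they commute with the operators (2).

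Since $\pi$ is an isomorphism outside sets of measure zero, $\pi_*\pi^*T=T$ for smooth $T$. The composite is therefore the inclusion of smooth forms into currents, which represents the identity of $K(B)$. The second map defines $\operatorname{tr}$. ∎

## 3. The pole-order bound

Let $\jmath:U\to Y$ be the inclusion. We use the following theorem of Deligne [De, II.3.13–3.14, II.6.10], which is local on $Y$.

> **(D)** Suppose that no matrix $\operatorname{Res}_{E_i}\theta-c_i$ has a positive integer eigenvalue. Then the natural map $\bigl(\Omega_Y^\bullet(\log E)(\sum c_iE_i),\nabla\bigr)\to R\jmath_*\mathcal L$ is a quasi-isomorphism.

We also use that $\Omega_Y^p(\log E)(-E)$ is the sheaf of holomorphic $p$-forms whose pull-back to every $E_i$ vanishes. Indeed, if $E=\{y_1\cdots y_l=0\}$, both conditions on $\sum g_I\,dy_I$ say that $y_i$ divides $g_I$ whenever $i\le l$ and $i\notin I$.

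### Proof of Theorem 3(a) and (b)

Choose a resolution and put
$$L=\Omega_Y^\bullet(\log E)(q\pi^*D-E).$$
By the preceding remark, $L\subset K_Y(qD)$.

Let $m_{ij}$ be the multiplicity of $E_i$ in $\pi^*D_j$, and put $R_i=\sum_jm_{ij}(A_j-q)$. By admissibility, $R_i$ has no eigenvalue in $\mathbb Z_{\ge0}$. The matrices that occur in (D) for $L$ are $R_i+1$. So restriction is an isomorphism
$$\mathbb H^k(Y,L)\xrightarrow{\ \sim\ }H^k(U,\mathcal L).\tag{3}$$

By (1) and Lemma 4, this isomorphism factors as
$$\mathbb H^k(Y,L)\to\mathbb H^k(Y,K_Y(qD))\xrightarrow{\operatorname{tr}}h^k(qD)\to H^k(U,\mathcal L).$$
The last map is therefore surjective, which proves (a).

Now let $\omega$ be as in (b). We claim that $\pi^*\omega$ is a section of $L$. For a local equation $\varphi$ of $D$, the form $\alpha=\pi^*(\varphi^q\omega)$ is holomorphic. The equation $\nabla\omega=0$ gives
$$d\alpha+\pi^*(\theta-q\,d\varphi/\varphi)\wedge\alpha=0.$$
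Taking the residue at a general point of $E_i$ gives $R_i\,\alpha|_{E_i}=0$. Since $R_i$ is invertible, $\alpha$ pulls back to zero on every $E_i$. This proves the claim.

By (3), the class of $\pi^*\omega$ vanishes in $\mathbb H^k(Y,L)$, and hence in $\mathbb H^k(Y,K_Y(qD))$. Applying $\operatorname{tr}$ shows that the class of $\omega$ vanishes in $h^k(qD)$. This says that $\omega\in\nabla\Gamma^{k-1}((q+k-1)D)$. ∎

### Dimca's conjecture

**Corollary 5.** *Let $f\in\mathbb C[x_0,\dots,x_n]$ be homogeneous and nonconstant. Let $R=a/f^q$, with $a$ a polynomial, be homogeneous of degree $-n-1$. If $R\in\sum_i\partial_i\mathbb C[x,1/f]$, then there are polynomials $g_i$ with*
$$R=\sum_i\partial_i\bigl(g_i/f^{q+n-1}\bigr).$$

*Proof.* Let $\iota$ be contraction with the Euler field, and put $dx=dx_0\wedge\dots\wedge dx_n$. Give $x_i$ and $dx_i$ degree one. On forms of degree zero, $d\iota+\iota d=0$.

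By hypothesis $R\,dx=d\beta_0$, and we may take $\beta_0$ homogeneous of degree zero. Then $\omega=\iota(R\,dx)=-d\iota\beta_0$ is an exact form in $\Gamma^n(qD)$ on $\mathbb P^n\setminus\{f=0\}$. Theorem 3(b) gives $\omega=d\eta$ with $\eta\in\Gamma^{n-1}((q+n-1)D)$.

The numerator of $\eta$ is killed by $\iota$. Exactness of the Koszul complex in positive degrees gives $\eta=-\iota\beta$, where $\beta$ has degree zero and $f^{q+n-1}\beta$ is polynomial. Then $\iota\,d\beta=d\eta=\iota(R\,dx)$. As $\iota$ is injective on $(n+1)$-forms, $d\beta=R\,dx$. ∎

The corollary holds over every field of characteristic zero. Indeed, it asserts the solvability of a linear system over a finitely generated subfield, which embeds in $\mathbb C$.

We now translate it into the notation of [La]. Let $T_l^p$ be the space of polynomial $p$-forms of degree $l\deg f$, and let $D_f=d-df\wedge$. The conjecture says that every $D_f$-exact $\alpha\in T^{n+1}_{\le q}$ lies in $D_fT^n_{\le q+n-1}$.

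Put $\mu(\gamma)=(l-1)!\,\gamma/f^l$ for $\gamma\in T_l^p$, so that $\mu D_f=d\mu$. Corollary 5 gives $\beta\in T^n_{q+n-1}$ with $\mu(\alpha-D_f\beta)=0$. For $\gamma\in T_l^{n+1}$ we have
$$D_f(\iota\gamma)=(\deg f)(l\gamma-f\gamma)\in\ker\mu.$$
Subtracting such elements with $l\le q+n-1$ moves $\alpha-D_f\beta$ into $T^{n+1}_{q+n}$, where $\mu$ is injective. This proves the conjecture.

## 4. Sharpness: proof of Theorem 3(c)

It suffices to treat $k=n\ge2$. An example on $\mathbb P^k$ pulls back to $\mathbb P^n$ by linear projection, and any primitive restricts back to $\mathbb P^k$.

We use the example of Briançon and Skoda [BS]:
$$\phi=(x_1\cdots x_n)^3+\sum_{i=1}^n x_i^{3n-1}.$$
Let $D\subset\mathbb P^n$ be defined by its homogenization. Let $J$ be the Jacobian ideal of $\phi$ in $\mathcal O=\mathbb C\{x\}$.

The lowest-degree terms of the $\partial_i\phi$ are nonzero multiples of $x_i^{3n-2}$, and these form a regular sequence. Hence the monomials with all exponents at most $3n-3$ form a basis of $\mathcal O/J$. Also
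$$(3n-1)\phi-\sum_i x_i\partial_i\phi=-(x_1\cdots x_n)^3.$$
It follows that
$$\phi^{n-1}\notin J.\tag{4}$$

Consider the Brieskorn lattice $\mathcal H=\Omega^n_0/(d\phi\wedge d\Omega_0^{n-2})$, formed from germs at the origin. By [Br, Se], it is a free $\mathbb C\{t\}$-module of finite rank, where $t$ acts as $\phi$. Moreover, $\mathcal H[t^{-1}]$ has a regular singular connection with $\partial_t[d\phi\wedge\eta]=[d\eta]$.

The operator $b[d\eta]=[d\phi\wedge\eta]$ on $\mathcal H$ satisfies $\partial_tb=1$, so it is injective. We have $\mathcal H/b\mathcal H=(\mathcal O/J)\,dx$, where now $dx=dx_1\wedge\dots\wedge dx_n$.

By regularity there is a lattice $\Lambda\subset\mathcal H[t^{-1}]$ stable under $\partial_tt$. Since $\phi$ is nilpotent modulo $J$, we may multiply $\Lambda$ by a power of $t$ and assume that
$$t^M\mathcal H\subset\Lambda\subset b\mathcal H$$
for some $M$. For $z\in\Lambda$, write $tz=by$. Then $y=\partial_ttz\in\Lambda$, so $t\Lambda\subset b\Lambda$. Thus $t$ and $b$ induce maps of finite-dimensional spaces
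$$\bar t,\bar b:\mathcal H/\Lambda\to\mathcal H/b\Lambda,$$
and $\bar b$ is injective.

Let $q\ge n+M+2$. The form $dx/\phi^q$ belongs to $\Gamma^n(qD)$. By Theorem 3(a), we can make it exact by subtracting a form in $\Gamma^n((n+1)D)$. We obtain an exact form $\omega_q\in\Gamma^n(qD)$ that near the origin equals
$$(dx-\phi^{M+1}\gamma_q)/\phi^q,$$
with $\gamma_q$ holomorphic.

Suppose that, for infinitely many $q$, the form $\omega_q$ has a primitive of pole order $l=q+n-2$. Write it near the origin as $\eta_q/\phi^l$. Then
$$\phi^{n-1}(dx-\phi^{M+1}\gamma_q)=\phi\,d\eta_q-l\,d\phi\wedge\eta_q.$$
Since $t^{M+1}\mathcal H\subset b\Lambda$, the fixed class $z=[\phi^{n-1}dx]\in\mathcal H/b\Lambda$ satisfies
$$z=(\bar t-l\bar b)y_q,\qquad y_q=[d\eta_q].$$
Injectivity of $\bar b$ gives $\|y_q\|=O(1/l)$. Hence $z=\lim\bar b(-ly_q)$ lies in the closed subspace $\operatorname{im}\bar b$. This means that $\phi^{n-1}\in J$, contradicting (4). ∎

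## 5. Relative cohomology

In this section $e=1$ and $\nabla=d$. Let $F$ and $G$ be the divisors of nonzero multihomogeneous forms $f$ and $g$ on $X$, each of total degree at most $\delta$. Assume that $G$ is ample. Put
$$D=F+G,\qquad V=X\setminus G,\qquad U=X\setminus D,\qquad N=(5\delta)^{4n+2}.$$

**Proposition 6.** *Put $B_i=(2n+3)(NG-F)+i(n+1)D$. Then*
$$\dim H^k(V,V\cap F)=\operatorname{rank}\bigl(h^k(B_0+D)\to h^k(B_1+D)\bigr).$$
*The forms in $K(B_0+D)$ are regular on $V$, and the maps*
$$H^k(V,V\cap F)\to H^k(V),\qquad h^k(B_0+D)\to H^k(V)$$
*have the same image.*

The number $N$ controls how fast a tube around $F$ must shrink as it approaches $G$. We first make this precise.

Let $\Sigma$ be the product of the unit spheres in the spaces $\mathbb C^{n_i+1}$. The functions $u=|f|^2$ and $v=|g|^2$ on $\Sigma$ descend to smooth functions on $X$. For a continuous function $\psi:(0,\infty)\to(0,\infty)$, put
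$$T_\psi=\{x\in U: u(x)<\psi(v(x))\}.$$
All direct limits below are taken along restriction to smaller sets.

**Lemma 7.** *For $\lambda\ge N$, the natural map*
$$\varinjlim_{\varepsilon\to0}H^k(U,T_{\varepsilon v^\lambda})\longrightarrow\varinjlim_\psi H^k(U,T_\psi)$$
*is an isomorphism.*

*Proof.* The map $(u,v)$ has the same critical values on $X$ as on $\Sigma$. The manifold $\Sigma\subset\mathbb R^{2n+2\nu}$ is cut out by $\nu$ quadrics, and its complexification is smooth. On that complexification, the critical locus of $(u,v)$ is defined by Jacobian minors of degree at most $\nu+4\delta$. This is at most $5\delta$, because ampleness of $G$ gives $\nu\le\delta$.

The graph of $(u,v)$ over the critical locus is thus defined by equations of degree at most $5\delta$ in at most $4n+2$ variables. By the Bézout inequality, the degrees of its irreducible components sum to at most $N$. Linear projection does not increase degrees; see [He] for both facts. By generic smoothness, the projection to $\mathbb C^2$ has dimension at most one. Hence all critical values are zeros of a nonzero polynomial $P(u,v)$ of degree at most $N$.

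Write
$$P=u^a\bigl(v^lQ(v)+uR(u,v)\bigr),\qquad Q(0)\ne0,\quad l\le N.$$
For a sufficiently small $c\in(0,1)$, this polynomial has no zero in
$$\Delta=\{0<v<c,\ 0<u<cv^N\}.$$
By Ehresmann's theorem, the proper map $(u,v):X\to\mathbb R^2$ is a fibre bundle over $\Delta$, possibly with empty fibre.

It suffices to compare the direct limits of the groups $H^k(T_\psi)$. By cofinality, we may assume that $\varepsilon\le c$ and $\psi\le cv^\lambda$. Cover $U$ by
$$U'=\{v<c\},\qquad U''=\{v>c/2\}.$$
Each $T_\psi\cap U'$ is the preimage of a contractible open subset of $\Delta$. All inclusions between these preimages are therefore homotopy equivalences. On $U''$ and on $U'\cap U''$, the function $v$ stays in a compact subinterval of $(0,\infty)$, so there the two systems of tubes are mutually cofinal. The Mayer–Vietoris sequence and the five lemma finish the proof. ∎

For a resolution $\pi$, put $L(B)=\Omega_Y^\bullet(\log E)(\pi^*B)$. Let $\kappa:U\to V$ be the inclusion.

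**Lemma 8.** *Let $B=mG-rF$ with $r\ge1$ and $m\ge Nr$. Suppose that the ideal $\mathcal O_X(-mG)+\mathcal O_X(-rF)$ becomes invertible on $Y$. Put $\mathcal P=R\pi_*L(B)$. Then $\mathcal P|_V\cong\kappa_!\mathbb C_U$, and restriction is an isomorphism*
$$\mathbb H^k(X,\mathcal P)\xrightarrow{\ \sim\ }\mathbb H^k(V,\mathcal P)=H^k(V,V\cap F).$$

*Proof.* Let $E^-$ be the union of the components of $E$ that have negative coefficient in $\pi^*B$. Outside $E^-$, the map $L(B)\to R\jmath_*\mathbb C_U$ is a quasi-isomorphism by (D).

At a point of $E^-$, choose local coordinates adapted to $E$ with $\{y_1=0\}\subset E^-$. The Lie derivative along $y_1\partial/\partial y_1$ multiplies each monomial form in $L(B)$ by a positive integer, so it is bijective on the stalk. By Cartan's formula it is also null-homotopic. Hence $L(B)$ is acyclic along $E^-$.

On $Y_V=\pi^{-1}(V)$, the divisors $E$ and $E^-$ agree. Proper base change now gives $\mathcal P|_V\cong\kappa_!\mathbb C_U$.

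Let $Y'$ be either $Y$ or $Y_V$, and let $O$ range over the open neighbourhoods of $E^-\cap Y'$ in $Y'$. Since $Y'$ is paracompact,
$$\varinjlim_O\mathbb H^*(O,L(B))=\mathbb H^*(E^-\cap Y',L(B)|_{E^-\cap Y'})=0.$$
The long exact sequence for supports, followed by excision, gives
$$\mathbb H^k(Y',L(B))=\varinjlim_O\mathbb H^k_{Y'\setminus O}(Y',L(B))=\varinjlim_OH^k(U,U\cap O).\tag{5}$$
These identifications are compatible with restriction from $Y$ to $Y_V$. It remains to describe cofinal families of neighbourhoods.

By the hypothesis on the ideal, locally on $Y$ one of $f^r$ and $g^m$ divides the other. Thus $u^r/v^m$ extends to a continuous map $Y\to[0,\infty]$ with zero set $E^-$. Since $Y$ is compact, the sets $\{u^r/v^m<\varepsilon^r\}$ are cofinal among the neighbourhoods of $E^-$. They meet $U$ in $T_{\varepsilon v^{m/r}}$.

On $Y_V$, the zero set of $u$ is $E^-\cap Y_V$, and $v:Y_V\to(0,\infty)$ is proper. Outside a given $O$, the function $u$ therefore has a positive lower bound over each compact interval of values of $v$. So the sets $\{u<\psi(v)\}$ are cofinal. They meet $U$ in $T_\psi$.

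By (5), the restriction map is the map of Lemma 7 with $\lambda=m/r$. It is therefore an isomorphism. ∎

### Proof of Proposition 6

Each of $B_0,B_1,B_2$ has the form $mG-rF$ with $r\ge1$ and $m\ge Nr$. Each is ample, since $N>\delta$. Choose a resolution that principalizes the product of $\mathcal O_X(-D)$ and the three ideals of Lemma 8. Put
$$\mathcal P_i=R\pi_*L(B_i),\qquad K_i=K(B_i+D).$$

Since $E\le\pi^*D$ and forms have degree at most $n$, we have
$$L(B_i)\subset K_Y(B_i+D)\subset L(B_{i+1}).$$
Composing these inclusions with trace and pull-back gives morphisms
$$\mathcal P_0\xrightarrow{t_0}K_0\xrightarrow{p_0}\mathcal P_1\xrightarrow{t_1}K_1\xrightarrow{p_1}\mathcal P_2.$$
All of them are the identity over $U$. By Lemma 4, $t_1p_0$ is the inclusion $K_0\to K_1$.

The map $p_it_i$ is an isomorphism over $V$, because it is one over $U$ and both sides are acyclic along $V\setminus U$. By Lemma 8 it induces an isomorphism on $\mathbb H^k(X,-)$. Hence $p_0$ is surjective and $t_1$ is injective on hypercohomology. The image of $t_1p_0$ is therefore isomorphic to
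$$\mathbb H^k(X,\mathcal P_1)=H^k(V,V\cap F).$$
Together with (1), this proves the first assertion.

For $p\le n$, the coefficient of $F$ in $B_1+D+pD$ is $p-n-1<0$. Thus $K_0|_V\subset K_1|_V\subset\Omega_V^\bullet$. The composite
$$\kappa_!\mathbb C_U\cong\mathcal P_1|_V\xrightarrow{t_1}K_1|_V\to\Omega_V^\bullet\cong\mathbb C_V$$
is the identity over $U$, so by adjunction it is the canonical map. Composing it with $p_0$ gives the inclusion $K_0|_V\to\Omega_V^\bullet$. Since $p_0$ is surjective on $\mathbb H^k(X,-)$, the two images in $H^k(V)$ agree. ∎

## 6. The algorithms

### Linear algebra

For $B=\sum \beta_jD_j$, the elements of $\Gamma^p(B)$ are the forms $\alpha/\prod f_j^{\beta_j}$, where $\alpha$ is a polynomial $p$-form of the same multidegree as $B$, killed by contraction with each Euler field.

On numerators, the inclusion into $\Gamma^p(B+D_j)$ is multiplication by $f_j$. With $f=\prod f_j$, the map $\nabla:\Gamma^p(B)\to\Gamma^{p+1}(B+D)$ is
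$$\alpha\longmapsto f\,d\alpha+\sum_j(A_j-\beta_j)\frac f{f_j}\,df_j\wedge\alpha.$$

Let $q$ be admissible, and let $\mathcal Z$ be a space of closed forms in $\Gamma^k(qD)$. By Theorem 3(b),
$$\operatorname{im}\bigl(\mathcal Z\to H^k(U,\mathcal L)\bigr)\cong(\mathcal Z+\mathcal B)/\mathcal B,\qquad
\mathcal B=\nabla\Gamma^{k-1}((q+k-1)D).\tag{6}$$
If $1$ is admissible, Theorem 3(a) and (6) with $q=k+1$ give the explicit formula
$$H^k(U,\mathcal L)\cong
\frac{\Gamma^k((k+1)D)\cap\ker\nabla}{\Gamma^k((k+1)D)\cap\nabla\Gamma^{k-1}(2kD)}.\tag{7}$$

The dimensions in (6), (7) and Proposition 6 reduce to matrix ranks, using
$$\dim P(\ker Q)=\operatorname{rank}\begin{pmatrix}P\\Q\end{pmatrix}-\operatorname{rank}Q.$$
The matrices are built by sums and iterated products from the matrices of multiplication, differentiation and contraction in monomial bases.

Suppose that the number and size of these matrices are at most $M$, and that their entries have bit size at most $(M\tau)^{O(1)}$. Then ranks, bases and solutions of linear systems can be computed in time $(M\tau)^{O(1)}$. Iterated products and ranks lie in uniform NC, so they can be computed in space $(\log (M\tau))^{O(1)}$ [BCP, Mu]. Restriction of scalars reduces these tasks over $\mathbb K$ to the same tasks over $\mathbb Q$. It remains to bound $M$ in each case.

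### Proof of Theorem 1

The local system $\mathcal V$ depends only on the $a_j$ modulo $\mathbb Z$. Put $\rho=\operatorname{Tr}_{\mathbb K/\mathbb Q}/[\mathbb K:\mathbb Q]$, and choose $A_j\in-a_j+\mathbb Z$ with $0\le\rho(A_j)<1$. Homogenize the $f_j$ and add
$$f_0=x_0,\qquad A_0=-\sum_{j\ge1}A_j\deg f_j.$$

We are now in the setting of Theorem 3 on $\mathbb P^n$, with $\mathcal L\cong\mathcal V$ and $\deg D\le\delta+1$. For every $j\ge0$ we have $\rho(A_j-1)<0$. Hence $1$ is admissible and (7) applies.

For constant coefficients, the wedge product of representatives of degrees $k$ and $l$ has pole order at most $k+l+2$. By (6), expressing it in the chosen basis amounts to solving a linear system.

All numerators involved are forms in $n+1$ variables of degree $O(n\delta)$. They lie in spaces of dimension at most
$$2^{n+1}\binom{n+O(n\delta)}{n}=\delta^{O(n)}.$$
So we may take $M=\delta^{O(n)}$. ∎

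### Proof of Theorem 2(a)

Discard zero forms. If no equations for a set remain, its complement is empty and has zero cohomology. Replace each remaining form $h$ by the $n+1$ forms $x_i^{\delta-\deg h}h$. We then have $s'\le s(n+1)$ forms, all of degree $\delta$.

Let $f_0,\dots,f_l$ be those defining $Z$. Following the classical Cayley trick, put
$$C(Z)=\Bigl\{(x,y)\in\mathbb P^n\times\mathbb P^l:\ \sum_j y_jf_j(x)\ne0\Bigr\}.$$
This is the complement of an ample divisor. Its projection to $\mathbb P^n\setminus Z$ is a fibre bundle with fibre $\mathbb C^l$, and hence a homotopy equivalence. So (7) computes $H^k(\mathbb P^n\setminus Z)$.

Only $k\le2n$ is needed. The forms involved therefore have degree $p\le2n+1$ and pole order at most $4n+1$, whatever the value of $l$. Their numerators lie in spaces of dimension at most
$$\binom{n+1+s'}{p}\binom{n+(4n+1)\delta}{n}\binom{s'+4n+1}{4n+1}=(s\delta)^{O(n)}.$$

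Let $Z'=Z\cap W$, defined by all the forms together. Then $C(Z)$ is obtained from $C(Z')$ by setting the additional $y$-coordinates to zero, compatibly with the projections to $\mathbb P^n$. Restricting the closed forms in (7) and applying (6) gives the rank of
$$H^k(\mathbb P^n\setminus Z')\to H^k(\mathbb P^n\setminus Z).$$
The long exact sequence then gives the dimensions of the relative groups. Since $S$ is closed in the oriented manifold $\mathbb P^n\setminus Z'$, Poincaré–Lefschetz duality gives
$$H^k_c(S)^*\cong H^{2n-k}(\mathbb P^n\setminus Z',\,\mathbb P^n\setminus Z).\qquad∎$$

### Proof of Theorem 2(b)

If $W=\mathbb P^n$, then $S$ is empty, so assume otherwise. Normalize the degrees as in (a).

**Step 1: reduce to $n+1$ equations for each set.** Suppose that $Z\ne\mathbb P^n$. Extract from its equations a basis $f_1,\dots,f_l$ of their span, so that $l\le(\delta+1)^n$. Put $h_\lambda=\sum_j\lambda^{j-1}f_j$.

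There are $\lambda_0,\dots,\lambda_n\in\{1,\dots,l\delta^n\}$ such that the $h_{\lambda_i}$ define $Z$. To see this, choose them successively. At each stage the zero set has at most $\delta^n$ irreducible components. On each component not contained in $Z$, the form $h_\lambda$ vanishes identically for at most $l-1$ values of $\lambda$. Some choice therefore lowers the dimension of all such components.

We try all $\delta^{O(n^2)}$ tuples. By Kollár's effective Nullstellensatz [Ko], a tuple works if and only if
$$f_j^{\delta^{n+1}}\in(h_{\lambda_0},\dots,h_{\lambda_n})\quad\text{for all }j.$$
By homogeneity, this is a linear system of size $\delta^{O(n^2)}$. The new coefficients have bit size $\tau\delta^{O(n)}$. Treat $W$ in the same way.

Put $Q=\mathbb P^n\setminus W$. Part (a) now computes its Betti numbers within the required bounds, which settles the case $Z=\mathbb P^n$. In the remaining case, rename the equations of $Z$ and $W$ as $f_0,\dots,f_n$ and $g_0,\dots,g_n$.

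**Step 2: reduce to a hypersurface.** Put
$$I=\Bigl\{(x,y)\in Q\times\mathbb P^n:\ \sum_j y_jf_j(x)=0\Bigr\}.$$
We claim that
$$b_k(S)=b_{k+2n}(I)-\sum_{i=0}^{n-1}b_{k+2n-2i}(Q).\tag{8}$$

The projection $p:I\to Q$ is proper. Its fibres are $\mathbb P^n$ over $S$ and hyperplanes in $\mathbb P^n$ elsewhere. Let $\chi$ and $\zeta$ be the hyperplane classes in $x$ and $y$, and put
$$\xi=\sum_{i=0}^n(-\delta\chi)^i\zeta^{n-i}\in H^{2n}(I).$$

Over $Q\setminus S$, the space $I$ is the bundle of lines in $\ker(\mathcal O^{n+1}\to\mathcal O(\delta))$. This kernel has total Chern class $(1+\delta\chi)^{-1}$, so $\xi$ vanishes there by the projective bundle relation. Therefore the morphism $\mathbb C_Q[-2n]\to Rp_*\mathbb C_I$ defined by $\xi$ factors through $\mathbb C_S[-2n]$.

Together with $1,\zeta,\dots,\zeta^{n-1}$, it gives a morphism
$$\bigoplus_{i=0}^{n-1}\mathbb C_Q[-2i]\ \oplus\ \mathbb C_S[-2n]\longrightarrow Rp_*\mathbb C_I.$$
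By proper base change this is an isomorphism on every stalk. Taking hypercohomology proves (8).

**Step 3: apply Proposition 6.** We use a form of Jouanolou's trick. On $X=(\mathbb P^n)^4$, with coordinates $x,y,z,w$, let $F$ and $G$ be the divisors of
$$f=\sum_jy_jf_j(x),\qquad g=\Bigl(\sum_jz_jg_j(x)\Bigr)\Bigl(\sum_jw_jy_j\Bigr).$$
The divisor $G$ is ample. The projection $V=X\setminus G\to Q\times\mathbb P^n$ is a bundle with fibre $\mathbb C^{2n}$, and $V\cap F$ is the preimage of $I$. Hence $b_k(V)=b_k(Q\times\mathbb P^n)$ is known, and $b_k(V\cap F)=b_k(I)$.

Proposition 6 computes $b_k(V,V\cap F)$. Together with (6) for the divisor $G$, it also computes the rank $r_k$ of $H^k(V,V\cap F)\to H^k(V)$. The long exact sequence gives
$$b_k(I)=b_k(V)-r_k+b_{k+1}(V,V\cap F)-r_{k+1},$$
and (8) then gives the Betti numbers of $S$.

Here $\dim X=4n$, and $f,g$ have total degree at most $\delta+3$. Thus $N=\delta^{O(n)}$. All numerators are forms of degree $\delta^{O(n)}$ in $4n+4$ variables, so $M=\delta^{O(n^2)}$. This gives the time bound.

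The space bound follows as well. The search in Step 1 needs only a counter of $O(n^2\log\delta)$ bits, and the algorithm composes a fixed number of space-bounded stages. ∎
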